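\documentclass[12pt]{article}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\newtheorem{Definition}{Definition}
\newtheorem{Theorem}{Theorem}
\newtheorem{Proposition}{Proposition}
\newtheorem{Corollary}{Corollary}
\newtheorem{Remark}{Remark}
\newtheorem{Question}{Question}
\newtheorem{Example}{Example}
\newtheorem{Claim}{Claim}
\def\Z{{\mathbb Z}}
\def\C{{\mathbb C}}
\def\HH{{\mathbb H}}
\def\XX{{\mathcal X}}
\def\YY{{\mathcal Y}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\inj}{inj}

\begin{document}
\title{Uniform rigidity for $1$-domination of knots}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A knot {\it $1$-dominates} another if there is a proper degree $1$ map between their exteriors. We show that if such a map between hyperbolic knots, or a degree $1$ map between closed hyperbolic $3$-manifolds, loses volume $\Delta$, then its kernel on fundamental groups is normally generated by at most $C\Delta$ elements, where $C$ is universal. Hence every strict domination between hyperbolic knots loses a definite amount of volume. We also show that a hyperbolic knot dominated by an alternating knot has meridian length less than $2$, which proves the conjectured bound for alternating knots themselves, and that the span of the Jones polynomial can grow under domination.
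\end{abstract}

\tableofcontents

\section{Introduction}\label{introduction}

Knots are tame and lie in the oriented $3$-sphere. For a knot $k$ we write $E(k)$ for its exterior, $c(k)$ for its crossing number and $M_2(k)$ for its double branched cover. The Gromov volume $V(k)$ of $E(k)$ is normalized to equal the hyperbolic volume when $k$ is hyperbolic.

Following Boileau, Boyer, Rolfsen and Wang \cite{BBRW}, we write $k\ge k'$ if there is a proper degree $1$ map $f:E(k)\to E(k')$, and $k>k'$ if also $k\neq k'$. We use the following facts from that paper. The relation $\ge$ is a partial order. The map $f$ is onto on fundamental groups and can be taken to be a homeomorphism on the boundary. If $k'$ is non-trivial, $f$ sends a meridian to a meridian. A connected sum dominates its summands, and a satellite dominates its pattern knot.

\subsection{Volume and $1$-domination}

If $k\ge k'$ then $V(k)\ge V(k')$. When both knots are hyperbolic, equality forces $k=k'$, by the theorem of Gromov and Thurston \cite{Th}. Soma extended this rigidity to Haken manifolds \cite{So1}, and in \cite{BBRW} it is combined with the genus to treat satellite knots.

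These results need the volumes to be exactly equal. Soma later proved that a degree $1$ map between closed hyperbolic $3$-manifolds of volume at most $v$ is homotopic to an isometry if it loses less than some $\varepsilon(v)>0$ of volume \cite{So3}. The rigidity theorem of \cite{BBCG} also allows a small loss, depending on a diameter bound. To our knowledge, no bound independent of the manifolds was known, nor any description of maps which lose a larger amount.

\subsection{Some open problems}\label{open problems}

We are concerned with three problems from \cite{BBRW}.

The first is to bound the length of a sequence $k_0>k_1>\dots>k_n$. Such sequences of $3$-manifolds are finite \cite{Ro} and have an a priori bound on their length \cite{So2}. Explicit bounds are given in \cite{BBRW} under special hypotheses on the Seifert surfaces or the Alexander polynomial of $k_0$.

The second is to determine which knots an alternating knot can dominate. Must they be alternating? Can one of them be non-trivial and have determinant $1$?

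The third, which goes back to \cite{Wan}, concerns the Jones polynomial. It is suggested in \cite{BBRW} that its degree might never increase under $1$-domination.

We settle the third problem, give a linear bound in the first for hyperbolic knots, and obtain partial answers to the second. We do not decide the questions of \cite{BBRW} on crossing number and bridge number.

\subsection{Outline of the paper}\label{outline}

Section \ref{Rigidity} contains the main result, Theorem \ref{rigidity}. For a degree $1$ map $f:M\to N$ between hyperbolic $3$-manifolds, the kernel of $f_*$ is normally generated by at most
$$C\,(\vol M-\vol N)$$
elements, where $C$ depends on nothing. Gromov--Thurston rigidity is the case of equal volumes. The theorem is also a relative form of the J\o rgensen--Thurston bound for the rank of $\pi_1M$ by a multiple of $\vol M$. The linear order is optimal.

In Section \ref{sequences} we deduce that there is a universal volume gap, and that a sequence starting at $k_0$ contains at most $1+CV(k_0)$ hyperbolic knots.

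In Section \ref{alternating} we give new obstructions to domination by an alternating knot (Theorem \ref{meridian}). They exclude all non-alternating torus knots and all hyperbolic knots of meridian length at least $2$. Applied to the identity map, they show that hyperbolic alternating knots have meridian length less than $2$. This bound had been conjectured on the basis of Thistlethwaite's computations (see \cite{ACFGK}, \cite{TT}). The best earlier bound we know is $3-6/c(k)$ \cite{ACFGK}.

Section \ref{Jones} shows that the span of the Jones polynomial can increase by an arbitrarily large amount.

\section{Rigidity via Gromov volume}\label{Rigidity}

\subsection{The theorem and two examples}

\begin{Theorem}[Uniform rigidity]\label{rigidity}
There is a constant $C$ with the following property. Let $M$ and $N$ be compact, connected, oriented $3$-manifolds whose interiors are hyperbolic of finite volume. Let $f:M\to N$ be a degree $1$ map which restricts to a homeomorphism between the (possibly empty) boundaries. Then the kernel of $f_*:\pi_1M\to\pi_1N$ is the normal closure of at most $C(\vol M-\vol N)$ elements.

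In particular, if $\vol M-\vol N<1/C$ then $f$ is homotopic to a homeomorphism.
\end{Theorem}

The last sentence follows from the rest by Mostow--Prasad rigidity. The proof does not give a numerical value for $C$.

\begin{Example}
{\rm The bound cannot be made sublinear. Let $N$ be closed and hyperbolic. By \cite{BW} some closed hyperbolic $M$ has a degree $1$ map to $N\,\sharp\,(S^1\times S^2)$, and hence to $N$. Pull back a connected $n$-fold cover $N_n\to N$ to a cover $M_n\to M$. Then $M_n\to N_n$ loses volume $n(\vol M-\vol N)$. It factors through a degree $1$ map to the connected sum of $N_n$ with $n$ copies of $S^1\times S^2$, so $b_1(M_n)\ge b_1(N_n)+n$. Its kernel therefore needs at least $n$ normal generators.}
\end{Example}

\begin{Example}\label{doubles}
{\rm The source must be hyperbolic. The $n$-twisted Whitehead double of the trefoil strictly dominates its pattern, a twist knot. Its Gromov volume is the volume of the Whitehead link complement, and the volumes of the twist knots tend to the same number as $n\to\infty$.}
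\end{Example}

\subsection{Proof of Theorem \ref{rigidity}}

The proof is divided into six claims. The first two concern the barycentre map of Douady--Earle \cite{DE} and Besson--Courtois--Gallot \cite{BCG}. The Jacobian bound is due to the latter authors, and near-equality in it was studied for a fixed manifold in \cite{FS}. What we need is that near-equality at a single point controls a ball of fixed size. The remaining claims use nerves of covers of the thick parts, as in \cite{Ge}, but pay only for the places where this control fails.

From now on $M=\HH^3/\Gamma$ and $N=\HH^3/\Gamma'$ denote the interiors. Let $K$ be the kernel of the epimorphism $f_*:\Gamma\to\Gamma'$, and put $\Delta=\vol M-\vol N$.

A non-elementary representation of a lattice admits a measurable equivariant map between the spheres at infinity \cite{BM}. Fix such a map $\phi:S^2\to S^2$ for $f_*$. The set of pairs with $\phi(\theta)=\phi(\theta')$ is $\Gamma$-invariant, and $\Gamma$ acts ergodically on $S^2\times S^2$ \cite{Zi}. Since $\Gamma'$ fixes no point of $S^2$, this set is null. Thus $\phi$ is {\it non-atomic}, meaning that the preimage of every point is null.

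Work in the ball model. Let $b_\theta$ be the Busemann function of $\theta\in S^2$ vanishing at $0$, and let $\lambda$ be the round probability measure. The visual measure at $x$ is $d\lambda_x=e^{-2b_\theta(x)}d\lambda$. For any non-atomic $\phi$, the function $y\mapsto\int b_{\phi(\theta)}(y)\,d\lambda_x(\theta)$ is proper and has positive definite Hessian \cite{DE,BCG}. Its unique critical point $y=F_\phi(x)$ is defined by
\begin{equation}\label{bary}
\int\nabla b_{\phi(\theta)}(y)\,d\lambda_x(\theta)=0 .
\end{equation}
The map $F_\phi$ is smooth, $F_{\rm id}={\rm id}$, and $F_{g'\phi g}=g'F_\phi\, g$ for isometries $g,g'$. Dominated convergence and the implicit function theorem give the following continuity property.

\medskip\noindent
$(*)$\quad {\it If non-atomic maps $\phi_n$ converge in measure to a non-atomic map $\phi_\infty$, then $F_{\phi_n}\to F_{\phi_\infty}$ in $C^1$ on compact sets.}

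\begin{Claim}\label{local}
For every non-atomic $\phi$ we have $|\Jac F_\phi|\le1$. There is a universal $\delta\in(0,1)$ such that, if $\Jac F_\phi(x)>1-\delta$, then $F_\phi$ maps $B(x,1)$ by a $2$-bilipschitz diffeomorphism onto a set containing $B(F_\phi(x),1/2)$.
\end{Claim}

\begin{proof}
Composing with isometries, assume $x=F_\phi(x)=0$. Regard points of $S^2$ as unit tangent vectors at $0$, and put
$$H=\int\phi\,\phi^{T}\,d\lambda,\qquad A=\int\phi\,\theta^{T}\,d\lambda .$$
At $0$ the gradient of $b_\theta$ is $-\theta$ and its Hessian is $I-\theta\theta^T$. Differentiating (\ref{bary}) gives $(I-H)\,dF_\phi=2A$. Since $\int\theta\theta^Td\lambda=I/3$, the Cauchy--Schwarz inequality gives $AA^T\le H/3$.

The eigenvalues $h_i$ of $H$ lie in $[0,1)$ and sum to $1$, so $a=\sqrt{3\det H}$ is at most $1/3$. We have $|\det A|\le a/9$. The inequality $(\sum_{i<j}h_ih_j)^2\ge3(\sum h_i)h_1h_2h_3$ yields
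$$\det(I-H)=\sum_{i<j}h_ih_j-\det H\ \ge\ a-a^2/3 .$$
Hence $|\Jac F_\phi(0)|\le 8/(9-3a)\le1$.

Now take a sequence of normalized maps $\phi_n$ whose Jacobians at $0$ tend to $1$. Then $a\to1/3$, so $H\to I/3$ and $\det A\to1/27$. Together with $AA^T\le H/3$, this forces $3A$ to approach $SO(3)$. After composing with rotations we may assume $3A\to I$. Then
$$\int|\phi_n(\theta)-\theta|^2\,d\lambda=2-2\,{\rm tr}\,A\longrightarrow0 .$$
By $(*)$ the maps $F_{\phi_n}$ converge to the identity in $C^1$ on compact sets. The existence of $\delta$ follows.
\end{proof}

For our equivariant $\phi$, the map $F_\phi$ descends to a map $F:M\to N$ inducing $f_*$.

\begin{Claim}\label{degree}
The map $F$ is proper of degree $1$, and $\int_M(1-\Jac F)=\Delta$.
\end{Claim}

\begin{proof}
Place a cusp of $M$ and the corresponding cusp of $N$ at $\infty$ in the upper half-space. On the cusp lattice, $f_*$ is the restriction of a real linear isomorphism $L$ of $\C$. After a homotopy, $f$ lifts to $(w,h)\mapsto(Lw,h)$ on a horoball.

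The function $\psi=\phi-L$ is periodic and finite almost everywhere. So, as $h\to\infty$, the rescaled maps
$$z\longmapsto\frac{\phi(w+hz)-Lw}{h}=Lz+\frac{\psi(w+hz)}{h}$$
converge to $L$ in measure, uniformly in $w$. By $(*)$, the point $F_\phi(w,h)$ stays within bounded distance of $(Lw,h)$. The geodesic homotopy from $f$ to $F$ is therefore proper, and $F$ has degree $1$. Since $|\Jac F|\le1$, the area formula gives $\int_M\Jac F=\vol N$.
\end{proof}

Let $Z=\{x\in M:\Jac F(x)\le1-\delta\}$ and $Z'=F(Z)$. Call a point of $N$ {\it simple} if it is not in $Z'$.

\begin{Claim}\label{simple}
Every simple point has exactly one preimage. Both $Z'$ and $F^{-1}(Z')$ have volume at most $2\Delta/\delta$.
\end{Claim}

\begin{proof}
The Jacobian is positive at every preimage of a simple point, and the degree is $1$. This proves the first assertion. Claims \ref{local} and \ref{degree} give $\vol Z'\le\vol Z\le\Delta/\delta$. Also $F$ maps $M\setminus F^{-1}(Z')$ onto $N\setminus Z'$ with Jacobian at most $1$. Hence
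$$\vol F^{-1}(Z')\le\vol M-(\vol N-\Delta/\delta)\le2\Delta/\delta.\qedhere$$
\end{proof}

By the Margulis lemma, fix a universal $\mu\le1/2$ with the following property: for all $t\le\mu$, the components of $\{\inj<t\}$ are tubes and cusps, bounded by disjoint embedded tori. Put $r=\mu/1000$ and
$$M_0=\{x\in M:\inj x\ge\mu\},\qquad N_0=\{y\in N:\inj y\ge125r\}.$$
These sets are compact and connected, and their fundamental groups map onto $\Gamma$ and $\Gamma'$. Distinct components of $N\setminus N_0$ lie in distinct components of $\{\inj<\mu\}$. As $\inj$ is $1$-Lipschitz, distinct boundary tori of $N_0$ are more than $\mu$ apart.

Let $y$ be a simple point with $\inj y\ge100r$. Claim \ref{local}, applied at the preimage of $y$, provides a local inverse $s_y:B(y,100r)\to M$ of $F$. Let $\Omega$ be the union of the balls $B(y,30r)$ over all such $y$.

\begin{Claim}\label{section}
The maps $s_y|B(y,30r)$ fit together to give a continuous map $s:\Omega\to M$ with $F\circ s={\rm id}$.
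\end{Claim}

\begin{proof}
If $B(y,30r)$ meets $B(y',30r)$, then $B(y',30r)\subset B(y,100r)$. The maps $s_y$ and $s_{y'}$ agree at $y'$, which has only one preimage. They are local inverses of $F$, so the set where they agree is open and closed. Hence they agree on $B(y',30r)$.
\end{proof}

Choose maximal $2r$-separated sets $X\subset M_0$ and $Y\subset N_0$. Call $x\in X$ {\it bad} if $B(x,r)\subset F^{-1}(Z')$, and $y\in Y$ {\it bad} if $B(y,r)\subset Z'$. Call the other points {\it good}. Let $v$ be the volume of a ball of radius $r$ in $\HH^3$. By Claim \ref{simple}, each of $X$ and $Y$ has at most
$$n=\frac{2\Delta}{\delta v}$$
bad points. If $y\in Y$ is good, then $B(y,29r)\subset\Omega$.

The open balls of radius $2r$ about the points of $X$ cover $M_0$, and those about the points of $Y$ cover $N_0$. Let $\XX$ be the $1$-skeleton of the nerve of the first family, and $\YY$ the nerve of the second. By volume comparison, each vertex of either complex lies in at most $D$ simplices, for a universal $D$.

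Sending edges to short geodesics gives a map $j:\XX\to M$ which is onto on $\pi_1$. Geodesic coning gives a map $\iota:\YY\to N$ which carries each simplex into any ball of radius $2r$ containing its vertices. A partition of unity gives $\kappa:N_0\to\YY$ with $\iota\kappa(z)\in B(z,2r)$ for all $z$. Put
$$N_1=\{z\in N_0:B(z,2r)\subset\Omega\}.$$

A hat will denote the pull-back of the covering $\HH^3\to N$, and the equivariant lift of a map. Thus $\hat M=\HH^3/K$ is connected, $\Gamma'$ acts freely on it, and $\pi_1\hat M=K$. The spaces $\hat N_0\subset\HH^3$ and $\hat\XX$ are also connected, and $\hat\jmath:\hat\XX\to\hat M$ is onto on $\pi_1$. We shall make $\hat M$ simply connected by attaching few $\Gamma'$-orbits of cells.

\begin{Claim}\label{target}
There is a complex $W$, obtained from $\hat M$ by attaching free $\Gamma'$-orbits of cells of dimension at least $2$, of which at most $(D+1)n$ have dimension $2$, and there is an equivariant map $\sigma:\hat N_0\to W$, such that
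\begin{enumerate}
\item[$(1)$] $\sigma|\hat N_1$ is equivariantly homotopic to $\hat s$;
\item[$(2)$] $\sigma$ is trivial on $\pi_1$.
\end{enumerate}
\end{Claim}

\begin{proof}
Let $\YY_1\subset\YY$ consist of the simplices which $\iota$ maps into $\Omega$. It contains every simplex with a good vertex, so it omits at most $Dn$ simplices. Define $\tau=\hat s\circ\hat\iota$ on $\hat\YY_1$. Extend $\tau$ equivariantly over the $1$-skeleton of $\hat\YY$, with values in the connected space $\hat M$. Then extend it over each remaining orbit of simplices by attaching an orbit of cells to the target. This uses at most $Dn$ orbits of $2$-cells. Put $\sigma=\tau\circ\hat\kappa$.

If $z\in N_1$ then $\kappa(z)\in\YY_1$, and the geodesic from $z$ to $\iota\kappa(z)$ lies in $\Omega$. Applying $s$ to these geodesics gives the homotopy in (1).

The space $\HH^3$ is the union of $\hat N_0$ with horoballs and lifts of tubes. So $\pi_1\hat N_0$ is normally generated by lifts of the meridians of the tubes of $N\setminus N_0$. Let $T$ be the boundary of such a tube.

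Suppose first that $T\subset N_1$. The group $s_*\pi_1T\le\Gamma$ is abelian, so it is cyclic or lies in a cusp subgroup. Its image under $f_*$ is the image of $\pi_1T$ in $\Gamma'$, which is infinite cyclic. Since $f_*$ is injective on cusp subgroups, in either case it is injective on $s_*\pi_1T$. Hence $s$ sends the meridian of $T$ to a null-homotopic loop. By (1), $\sigma$ kills the lifts of this meridian.

If $T\not\subset N_1$, then some bad point of $Y$ lies within $2r$ of $T$. No point is this close to two different tori, so there are at most $n$ such tubes. For each of them, attach one orbit of $2$-cells along the image of a lifted meridian. Now (2) holds.
\end{proof}

\begin{Claim}\label{source}
The complex $W$ can be made simply connected by attaching at most $Dn$ further orbits of $2$-cells.
\end{Claim}

\begin{proof}
Let $x\in X$ be good, and choose $x'\in B(x,r)$ such that $y=F(x')$ is simple. We first show that $y$ is thick. Choose lifts with $F_\phi(\tilde x')=\tilde y$. Suppose that a non-trivial $g\in\Gamma'$ moves $\tilde y$ by less than $(\mu-r)/2$. By Claim \ref{local}, $g\tilde y$ is the image of a point of $B(\tilde x',\mu-r)$ other than $\tilde x'$. This ball embeds in $M$, so $y$ has two preimages, which is impossible. Therefore $\inj y\ge(\mu-r)/4>249r$.

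It follows that $B(y,10r)\subset N_1$. The edges of $\XX$ at $x$ are mapped by $j$ into $B(x',5r)$. The map $F$ sends this ball into $B(y,10r)$, and $s\circ F$ is the identity on it.

Let $\XX_1\subset\XX$ be the union of the edges with a good endpoint. It omits at most $Dn$ edges. We have shown that $Fj(\XX_1)\subset N_1$ and that $sFj=j$ on $\XX_1$. Extend $\hat F\hat\jmath\,|\hat\XX_1$ to an equivariant map $u:\hat\XX\to\hat N_0$, using the connectedness of $\hat N_0$. By Claim \ref{target}(1), the maps $\hat\jmath$ and $\sigma u$ from $\hat\XX$ to $W$ are equivariantly homotopic on $\hat\XX_1$.

Extend this homotopy equivariantly over the remaining vertices. It extends over each remaining orbit of edges after one orbit of $2$-cells has been attached to $W$. Call the resulting complex $W'$. In $W'$ the map $\hat\jmath$ is homotopic to $\sigma u$, so it is trivial on $\pi_1$ by Claim \ref{target}(2). It is also onto on $\pi_1$, since no $1$-cells were added to $\hat M$. Thus $\pi_1W'=1$.
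\end{proof}

The attaching loops of the $2$-cells of $W'$ can be homotoped into $\hat M$, where they normally generate $K=\pi_1\hat M$. The loops in one $\Gamma'$-orbit represent elements of $K$ which are conjugate in $\Gamma$. So $K$ is the normal closure in $\Gamma$ of at most $(2D+1)n$ elements. Theorem \ref{rigidity} follows, with $C=2(2D+1)/(\delta v)$. \qed

\section{Length of $1$-domination sequences via volume}\label{sequences}

In this section $C$ is the constant of Theorem \ref{rigidity}.

\begin{Corollary}\label{gap}
If $k>k'$ and both knots are hyperbolic, then $V(k)-V(k')\ge1/C$. For any knot $k_0$, a sequence $k_0>k_1>\dots>k_n$ contains at most $1+CV(k_0)$ hyperbolic knots.
\end{Corollary}

\begin{proof}
If the loss of volume is less than $1/C$, the domination is homotopic to an orientation-preserving homeomorphism, and $k=k'$ by \cite{GL}. The hyperbolic members of a sequence again form a strictly decreasing sequence, and all have volume at most $V(k_0)$.
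\end{proof}

Since $V(k_0)$ is at most a constant multiple of $c(k_0)$, the bound is linear in the crossing number. It requires nothing of the Seifert surfaces or the Alexander polynomial of $k_0$. The same argument bounds by $C\vol M_0$ the length of any sequence $M_0\to M_1\to\cdots$ of degree $1$ maps between pairwise non-homeomorphic closed hyperbolic $3$-manifolds.

When $k\ge k'$, the Alexander modules split as $\Lambda_k=\Lambda_{k'}\oplus\Lambda$ \cite{BBRW}. The loss of volume controls the second summand.

\begin{Corollary}
If $k\ge k'$ and both knots are hyperbolic, then $\Lambda$ is generated over $\Z[t^{\pm1}]$ by at most $C(V(k)-V(k'))$ elements. The same number of elements generate the kernel of $H_1(M_2(k))\to H_1(M_2(k'))$.
\end{Corollary}

\begin{proof}
The kernel $K$ of $f_*$ lies in the commutator subgroup, and $\Lambda$ is its image in $\Lambda_k$. So normal generators of $K$ generate $\Lambda$ as a module. For the last assertion, recall that $H_1(M_2(k))=\Lambda_k/(t+1)\Lambda_k$.
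\end{proof}

Example \ref{doubles} shows that volume alone cannot bound the steps between satellite knots. The following remains open here.

\begin{Question}
Is the length of every sequence $k_0>k_1>\dots>k_n$ at most a universal multiple of $c(k_0)$?
\end{Question}

\section{Alternating knots and $1$-domination}\label{alternating}

\begin{Definition} $\;$\\
{\rm $(1)$ The {\it meridian length} of a hyperbolic knot is the length of a geodesic meridian on the boundary of its maximal cusp.

\noindent $(2)$ A group is {\it diffuse} \cite{Bo} if every non-empty finite subset $S$ has an element $a$ such that, for each $h\ne1$, at least one of $ha$ and $h^{-1}a$ lies outside $S$.}
\end{Definition}

Left-orderable groups are diffuse. Part (3) below therefore strengthens the obstruction in \cite{BBRW}, which rests on the theorem of Boyer, Gordon and Watson \cite{BGW} that $\pi_1M_2(k)$ is not left-orderable for alternating $k$. The idea of examining an extremal arc of the diagram comes from their proof, and the convexity argument is in the spirit of \cite{Bo}.

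\begin{Theorem}\label{meridian}
Suppose that $k$ is alternating and $k\ge k'$, with $k'$ non-trivial.

\noindent $(1)$ If $k'$ is hyperbolic, its meridian length is less than $2$.

\noindent $(2)$ If $k'$ is a torus knot, it is a $(2,q)$ torus knot, and so is alternating.

\noindent $(3)$ The group $\pi_1M_2(k')$ is not diffuse.
\end{Theorem}

\begin{proof}
Fix an alternating diagram of $k$. Each arc passes over exactly one crossing. Draw an arrow from each arc to the two under-arcs at that crossing. The resulting directed graph is connected, and each vertex has two incoming and two outgoing arrows. Hence some arrow leaves every non-empty proper set of arcs.

Given an epimorphism from $\pi_1E(k)$ to a non-cyclic group, label each arc by the image of its Wirtinger generator. The labels are not all equal. Applying the last remark to the set of arcs with a given label, we obtain:

\medskip\noindent
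$(**)$\quad {\it For every label $x$ there is a label $y\ne x$ such that $xyx^{-1}$ or $x^{-1}yx$ is also a label.}
\medskip

For (1) and (2), let $G\subset PSL_2(\C)$ be a non-cyclic discrete group. Assume that the stabilizer of $\infty$ consists of translations, and that the horoball of height $1$ at $\infty$ is disjoint from its other translates. Then every element of $G$ not fixing $\infty$ has lower left entry of modulus at least $1$. Suppose that $\pi_1E(k)$ maps onto $G$, sending a meridian to the translation $m(z)=z+\ell$. We show that $|\ell|<2$.

For $x=gmg^{-1}$ with $g\in G$, let $v_x\in\C^2$ be the first column of $g$. Up to sign it depends only on $x$. The unipotent lift of $x$ acts on $\C^2$ by
$$w\longmapsto w+\ell\det(v_x,w)\,v_x .$$
If $x\neq y$ are two conjugates of $m$, then $|\det(v_x,v_y)|\ge1$.

Choose a label $x$ for which the Euclidean norm $\|v_x\|$ is largest. Let $y\ne x$ and $y'=x^{\pm1}yx^{\mp1}$ be labels given by $(**)$. With a suitable choice of signs,
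$$v_{y'}-v_y=\pm\,\ell\det(v_x,v_y)\,v_x .$$
As $v_x$ and $v_y$ are linearly independent, so are $v_y$ and $v_{y'}$. Therefore
$$|\ell|\,\|v_x\|\ \le\ \|v_{y'}-v_y\|\ <\ \|v_{y'}\|+\|v_y\|\ \le\ 2\|v_x\| ,$$
and $|\ell|<2$.

(1) Take $G=\pi_1E(k')$, with the maximal cusp at height $1$. Then $|\ell|$ is the meridian length of $k'$.

(2) Let $k'$ be a $(p,q)$ torus knot with $p,q\ge2$. Its group modulo the centre is the orientation-preserving subgroup $G$ of the reflection group of the triangle
$$\{z:\ {\rm Im}\,z>0,\ |z|\ge1,\ -\cos(\pi/p)\le{\rm Re}\,z\le\cos(\pi/q)\}.$$
The horoball of height $1$ is disjoint from its other translates. A meridian and a regular fibre generate the peripheral subgroup, so the meridian maps to a generator of the stabilizer of $\infty$. Thus $|\ell|=2\cos(\pi/p)+2\cos(\pi/q)$, which is less than $2$ only if $p$ or $q$ equals $2$.

(3) Take labels in the quotient of $\pi_1E(k')$ by the square of a meridian. This group contains $\pi_1M_2(k')$ with index $2$, and it is not cyclic, by the solution of the Smith conjecture. The labels are involutions outside $\pi_1M_2(k')$. Fix one label $x_0$, and let $S\subset\pi_1M_2(k')$ be the set of elements $xx_0$ with $x$ a label. Given $a=xx_0\in S$, take $y$ as in $(**)$ and put $h=yx\ne1$. Both $ha=yx_0$ and $h^{-1}a=(xyx)x_0$ lie in $S$. So the group is not diffuse.
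\end{proof}

Taking $k'=k$ proves the conjecture mentioned in Section \ref{outline}.

\begin{Corollary}
Every hyperbolic alternating knot has meridian length less than $2$.
\end{Corollary}

Purcell has constructed hyperbolic knots whose meridian lengths approach $4$ \cite{Pu}. All but finitely many of them are dominated by no alternating knot.

Part (2) excludes the $(3,5)$ torus knot. This knot has determinant $1$ and its double branched cover is the Poincar\'e sphere, so neither left-orderability nor the L-space condition can exclude it. With this case removed, the determinant question reduces to a conjecture recalled in \cite{BBRW}.

\begin{Corollary}
Assume that every irreducible integral homology $3$-sphere other than $S^3$ and the Poincar\'e sphere has left-orderable fundamental group. Then no alternating knot $1$-dominates a non-trivial knot of determinant $1$.
\end{Corollary}

\begin{proof}
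Otherwise, passing to a summand, an alternating knot dominates a prime knot $k'$ of determinant $1$. Then $M_2(k')$ is an irreducible homology sphere other than $S^3$. By Theorem \ref{meridian}(3) and the assumption, it is the Poincar\'e sphere. By the orbifold theorem \cite{BP}, $k'$ is the $(3,5)$ torus knot or its mirror image. This contradicts Theorem \ref{meridian}(2).
\end{proof}

\section{Jones invariant}\label{Jones}

Write $J_k(t)$ for the Jones polynomial. Its top degree is not monotone for a simple reason: it equals $3$ for the square knot and $4$ for one of its trefoil summands. So the degree in the suggestion of \cite{BBRW} should be read as the span, the difference between the highest and lowest exponents.

\begin{Proposition}
Let $p,q\ge2$ be coprime and put $n=2pq+1$. Let $k$ be the $(2,n)$ cable of the $(p,q)$ torus knot, and $k'$ the $(2,n)$ torus knot. Then $k>k'$, but
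$${\rm span}\,J_k=pq+p+q\ <\ 2pq+1={\rm span}\,J_{k'} .$$
\end{Proposition}

\begin{proof}
The knot $k'$ is the pattern of $k$, so $k>k'$. Put $[a]=(t^{a/2}-t^{-a/2})/(t^{1/2}-t^{-1/2})$. Let $\tilde J_a$ be the $a$-dimensional coloured Jones polynomial, normalized to equal $[a]$ on the unknot, and set $\tilde J_{-a}=-\tilde J_a$. In particular $\tilde J_2=[2]\,J$. For the $(p,q)$ cable $k_{p,q}$ of a knot $k_c$, the cabling formula \cite{Mo} reads
$$\tilde J_a(k_{p,q})=t^{pq(a^2-1)/4}\sum_{i=-(a-1)/2}^{(a-1)/2}t^{-qi(pi+1)}\,\tilde J_{2pi+1}(k_c).$$
So the $(2,n)$ cable of $k_c$ satisfies $[2]\,J=t^{3n/2}\big(t^{-n}\tilde J_3(k_c)-1\big)$.

When $k_c$ is the unknot, the expression in parentheses has span $n+1$, and so ${\rm span}\,J_{k'}=n$. When $k_c$ is the $(p,q)$ torus knot, the same formula gives
$$\tilde J_3(k_c)=t^{2pq}+t^{pq-q}[2p+1]-t^{pq+q}[2p-1].$$
Then $t^{-n}\tilde J_3(k_c)-1$ has highest exponent $0$ and lowest exponent $-(pq+p+q+1)$. Dividing by $[2]$ lowers the span by $1$.
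\end{proof}

\begin{Remark}
{\rm The smallest example is the $(2,13)$ cable of the trefoil, of span $11$, which dominates the $(2,13)$ torus knot, of span $13$. In general the span increases by $(p-1)(q-1)$, and the ratio of the two spans tends to $2$ as $p,q\to\infty$.}
\end{Remark}

\end{document}
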